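# Verification of FIFO Machines with Few Loops, and Post's Problem with Three Pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Reachability is NP-complete for flat FIFO machines, whose loops never meet, and undecidable for general ones. We determine the number of loops at which decidability is lost. Reachability is decidable for machines with two loops and any number of channels. It is undecidable for machines with three loops and a single channel. The lower bound comes from our main result: Post's correspondence problem is undecidable for three pairs of words. The best previous bound that we know of is five pairs, and the problem is decidable for two, so this completes its classification by the number of pairs.

## 1. Introduction

### FIFO machines

A FIFO machine is a finite automaton that sends letters to unbounded queues and retrieves letters from them. It is the standard model of asynchronous protocols, and its reachability problem is undecidable [BZ83]. Verification therefore relies on subclasses, which also serve as under-approximations of general machines.

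### Flat machines

A machine is flat if none of its control states lies on two loops. The effect of iterating one loop can be computed exactly [BH99]. For flat machines, control-state reachability is NP-complete [EGM12], and so are reachability and several related problems [FP20]. Reachability stays NP-complete when channels are lossy [FP20, Sch21].

Finkel and Praveen [FP20] propose to verify a general machine by enumerating its flat sub-machines. A tool of this kind would be stronger if it could treat a few loops through a common state as one unit. Bollig, Finkel and Suresh [BFS22] allow nested loops, provided that the words sent to each channel belong to a bounded language. We ask how many loops can be handled with no assumption on the messages.

### Machines with few loops

Suppose that $k$ loops share a state and use one channel, and that loop $i$ sends $y(i)$ and retrieves $x(i)$. This is a normal system of Post with $k$ rules. If a sequence $u$ of loops leads from content $v$ to content $v'$, then $v\,y(u)=x(u)\,v'$. So our question is tied to Post's correspondence problem [Pos46] with $k$ pairs, written PCP($k$).

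Ehrenfeucht, Karhumäki and Rozenberg [EKR82] proved that PCP(2) is decidable. Undecidability was proved for seven pairs by Matiyasevich and Sénizergues [MS05], and for five by Neary [Nea15]. To our knowledge, the cases of three and four pairs have remained open.

### Contributions

We prove that PCP(3) is undecidable (Theorem 6.4). From the same construction we obtain that reachability and control-state reachability are undecidable for FIFO machines with one channel and three loops (Theorem 6.5). We also prove that reachability is decidable for two loops, whatever the number of channels (Theorem 3.1).

We take one idea from [Nea15]: some pairs contribute a single 0 to one side, and the other side later counts these zeros. We let the count take two values. Three pairs then describe a pointer that moves by jumps of two lengths and must always land on a 1. The main new step is to program such a pointer. Its position modulo a suitable integer serves as the state of an automaton drawn on a torus, and we use this observation twice.

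## 2. Preliminaries

Positions in a word $w$ start at 0. We write $w[i]$ for the letter at position $i$, $w_{<t}$ for the prefix of length $t$, and $|w|_a$ for the number of occurrences of $a$. For a binary word, $h_w(t)=|w_{<t}|_1$ is its *height* at time $t$. A *streak* is a maximal non-empty factor made of 1's.

### FIFO machines

**Definition 2.1.** A *FIFO machine* has finitely many control states, channels and letters. Each transition is labeled by $c!a$ (append $a$ to channel $c$), by $c?a$ (remove $a$ from the front of $c$), or by nothing. A *configuration* $(q,\mathbf w)$ consists of a control state and a word $\mathbf w(c)$ for each channel $c$. A *loop* is an elementary cycle of transitions.

**Problem (Reachability).** *Given:* a FIFO machine and two configurations. *Question:* does some run lead from the first to the second?

In *control-state reachability*, only the control state of the target is given.

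**Problem (PCP($k$)).** *Given:* two morphisms $x,y$ defined on an alphabet of $k$ letters. *Question:* is there a non-empty word $\sigma$ with $x(\sigma)=y(\sigma)$?

### Equations on words

Two words commute iff they are powers of a common word. Section 3 also uses two known results.

**Lemma 2.2** ([CK97]). *If $x(0)$ and $x(1)$ do not commute, then for all $u,u'\in\{0,1\}^*$ the words $x(0u)$ and $x(1u')$ have no common prefix of length $|x(01)|$.*

**Theorem 2.3** ([EKR82], see also [HHH02]). *Given morphisms $x,y$ on $\{0,1\}^*$ and words $v,v'$, one can decide whether $v\,y(u)=x(u)\,v'$ for some $u$.*

## 3. Decidability of Reachability for Two Loops

**Theorem 3.1.** *Reachability is decidable for FIFO machines with at most two loops.*

*Proof.* Flat machines are covered by [FP20], so suppose that two loops, named 0 and 1, share a state $q$. A path that avoids $q$ is acyclic. There are finitely many acyclic paths, and each induces a computable partial injection on configurations. So it suffices to decide whether some sequence of loops leads from $(q,\mathbf w)$ to $(q,\mathbf w')$. Call such a sequence *successful*. We only look at configurations with control state $q$.

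Let loop $i$ retrieve $x_c(i)$ from channel $c$ and send $y_c(i)$ to it. Define the vector $\mathbf z_i$ by $\mathbf z_i(c)=|y_c(i)|-|x_c(i)|$. If $\mathbf z_0$ and $\mathbf z_1$ are linearly independent, the lengths in $\mathbf w$ and $\mathbf w'$ determine how often each loop is used, and we try all sequences.

Otherwise both are integer multiples of one integer vector $\mathbf z$. Along any run, the length of channel $c$ is then $|\mathbf w(c)|+\kappa\,\mathbf z(c)$, for an integer $\kappa$ that does not depend on $c$. Call $c$ *active* if $\mathbf z(c)\ne0$.

*Case 1: for each active $c$, the words $y_c(0)$ and $y_c(1)$ are powers of a non-empty word $r_c$.* The content of $c$ is always in $v_c\,r_c^*$, where $v_c$ is a suffix of $\mathbf w(c)$ or of $r_c$. A configuration is thus described by $\kappa$, the words $v_c$, and the contents of the inactive channels, which have constant length. To fire a loop we only need this finite information and comparisons of $\kappa$ with constants. We obtain a one-counter automaton, for which reachability is decidable.

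*Case 2: for some active $c$, the words $y_c(0)$ and $y_c(1)$ do not commute.* Reversing time and mirroring all words exchanges sending and retrieving. So we may assume instead that $x_c(0)$ and $x_c(1)$ do not commute. We compute a bound on the length of $c$ along successful sequences. This bounds $\kappa$, and a finite search concludes.

Drop the index $c$. Let $\mu=\max_i|\mathbf z_i(c)|$, $\theta=|x(01)|$ and $\eta=\max(\theta,|w|,|w'|+\theta\mu)$. Say that $u$ *solves* $v$ if $v\,y(u)=x(u)\,w'$.

If $|v|>\eta$ and $u$ solves $v$, then $|u|>\theta$, so $v$ and $x(u)$ share a prefix of length $\theta$. By Lemma 2.2, all words that solve $v$ begin with the same letter $i$, and their remainders solve $x(i)^{-1}v\,y(i)$. By induction, they all agree until the length of the content first becomes at most $\eta$.

Whenever a successful sequence takes the length above $\eta$, the content is a word $v$ with $\eta<|v|\le\eta+\mu$, and the rest of the sequence solves $v$. For each of these finitely many words, we use Theorem 2.3 to decide whether some word solves it, and if so we find one, $u_v$. A successful sequence that meets $v$ is back at length at most $\eta$ within $|u_v|$ loops. This gives the bound. ∎

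## 4. Jump Systems

In a jump system, a binary word plays two roles. It is expanded into a tape, and it lists the jumps of a pointer on that tape.

**Definition 4.1.** A *jump system* is a tuple $(P,W_0,W_1,g_0,g_1,s)$, where $W_0,W_1\in\{0,1\}^P$, the *jumps* $g_0\neq g_1$ are positive integers, and $0\le s<\min(g_0,g_1)$. For a binary word $u$, let $W(u)$ be its image under the morphism $i\mapsto W_i$, and let
$$G(u)=g_0|u|_0+g_1|u|_1 .$$
The *marks* of $u$ are the positions $s+G(u_{<t})$ for $0\le t<|u|$. A non-empty word $u$ is a *solution* if $G(u)=P|u|$ and $W(u)$ has a 1 at every mark. The system is *simple* if $W_0=U0$ and $W_1=U1$ for a non-empty word $U$.

Note that a mark at position $z$ reads position $z\bmod P$ of $W_i$, where $i=u[\lfloor z/P\rfloor]$.

### From simple jump systems to three pairs

Given a simple jump system, define the morphism $C$ by $C(i)=0^s\,1\,0^{g_i-1-s}$, and the word $Y$ by $0^sY=C(U)\,0^s1$. Then
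$$0^s\,Y\,0^{g_i-1-s}=C(Ui)\qquad(i=0,1).\tag{1}$$
Our instance of PCP(3), on the alphabet $\{\mathsf a,\mathsf b,\mathsf f\}$, is the following.

| | $\mathsf a$ | $\mathsf b$ | $\mathsf f$ |
|---|---|---|---|
| $x$ | $C(0)$ | $C(1)$ | $C(1)$ |
| $y$ | $0$ | $0$ | $Y$ |

**Proposition 4.2.** *This instance has a solution iff the simple jump system has one.*

*Proof.* Let $u$ be a solution of the jump system and $V=W(u)$. Obtain $\sigma$ from $V$ by writing $\mathsf f$ at the marks, $\mathsf a$ for each 0, and $\mathsf b$ for each unmarked 1. Then $x(\sigma)=C(V)$. Cut $\sigma$ into factors of lengths $g_{u[0]},g_{u[1]},\ldots$. Each contains one $\mathsf f$, preceded by $s$ letters. By (1), $y$ maps factor number $t$ to $C(U\,u[t])$. Hence $y(\sigma)=C(V)$.

Conversely, let $x(\sigma)=y(\sigma)$ with $\sigma$ non-empty. Obtain $V$ from $\sigma$ by replacing $\mathsf a$ by 0 and $\mathsf b,\mathsf f$ by 1. Then
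$$C(V)=0^{r_0}Y0^{r_1}\cdots Y0^{r_n},$$
where $n=|\sigma|_{\mathsf f}\geq1$ and the $r_t$ count the letters before, between and after the occurrences of $\mathsf f$.

The word $C(V)$ starts with $s$ zeros and has one 1 for each letter of $V$. The 1 of a letter $i$ is followed by exactly $g_i-1$ zeros, or by $g_i-1-s$ zeros for the last letter. Since $g_0\ne g_1$, these numbers determine the letters. The word $Y$ begins and ends with 1, and its $P-1$ inner gaps spell $U$.

Therefore $V=W(u)$ for a word $u$ of length $n$. Moreover $r_0=s$, $r_t=g_{u[t-1]}-1$ for $0<t<n$, and $r_n=g_{u[n-1]}-1-s$. So the occurrences of $\mathsf f$ are at the marks of $u$, and $G(u)=|\sigma|=Pn$. ∎

### Recognizing blocks by residues

We now show how the residue of $G$ can force a word to be a concatenation of prescribed blocks. We draw the height of each block as a curve, with heights taken modulo $m$, and keep different curves apart.

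**Definition 4.3.** Let $m\ge5$. A non-empty set $\mathcal B\subseteq\{0,1\}^N$ is *separated modulo $m$ at time $t^*$* if the following holds for all distinct $B,B'\in\mathcal B$, with $\Delta=h_B-h_{B'}$. There are $p,q\in[0,N]$ with $p+2\le t^*\le q-2$ such that

- $\Delta(t)\equiv0\pmod m$ for $t\le p$ and for $t\ge q$;
- $\Delta(t)\not\equiv-1,0,1\pmod m$ for $p+2\le t\le q-2$.

Since $\Delta$ changes by at most one at each step, $\Delta\equiv\pm1$ holds only at times $p+1$ and $q-1$. Its values at times $p+2$ and $q-2$ are then $\pm2$, with the same respective signs.

**Lemma 4.4.** *Let $\mathcal B$ be separated modulo $m$ at some time, and let $P=Nm$. Suppose that $\gcd(g_0,N)=1$, that $g_1-g_0=Ne$ with $\gcd(e,m)=1$, and that $P$ divides $G(B)$ for all $B\in\mathcal B$. Put*
$$R=\{G(B_{<t})\bmod P : B\in\mathcal B,\ 0\le t<N\}.$$

1. *For words $w,w'$ of length less than $N$, we have $G(w)\equiv G(w')\pmod P$ iff $|w|=|w'|$ and $|w|_1\equiv|w'|_1\pmod m$.*
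2. *A word $u$ is in $\mathcal B^*$ iff $P$ divides $G(u)$ and $G(u_{<t})\bmod P\in R$ for all $t\le|u|$.*

*Proof.* We have $G(w)=g_0|w|+Ne|w|_1$. So the residue determines $|w|$ modulo $N$. For words of equal length, it determines exactly $|w|_1$ modulo $m$. This proves (1). The direct implication of (2) is clear.

Let $u$ be non-empty and satisfy the conditions in (2). Its length is a multiple of $N$. Let $w=u_{<N}$. For each $t\le N$, some $B\in\mathcal B$ *matches* $w$ at time $t$, meaning that $h_B(t)\equiv h_w(t)\pmod m$. Fix a word $B$ that matches at time $t^*$. We show that it matches at all times. Then $w=B$, and we conclude by induction on $|u|$.

Suppose that $B$ matches at a time $t\ge t^*$ but not at time $t+1$. Then $\varepsilon=w[t]-B[t]$ is $\pm1$. Let $B'$ match at time $t+1$, so that $h_{B'}-h_B\equiv\varepsilon$ at that time. For the pair $B,B'$ this forces $t+1=q-1$, and so $h_{B'}-h_B\equiv2\varepsilon$ at time $t$. Hence $B'[t]=B[t]-\varepsilon$, while $w[t]=B[t]+\varepsilon$. These cannot both be bits.

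The times before $t^*$ are treated symmetrically, with $p+1$ in place of $q-1$. ∎

## 5. Construction of a Block System

Fix a Turing machine $\mathcal M$, started on the empty tape. We construct a system of blocks in which each block checks a part of an earlier one. The system has a solution iff $\mathcal M$ halts.

### The cellular automaton

Let $\Gamma$ be an alphabet containing three *initial* symbols $\mathsf L,\mathsf S,\mathsf R$ and a further symbol $\mathsf H$, and let $\varphi:\Gamma^2\to\Gamma$. Row 0 is the bi-infinite word $\cdots\mathsf{LLSRR}\cdots$. Each following row is obtained by applying $\varphi$ to all pairs of neighbours. A pair is *coherent* if it is $\mathsf{LL}$, $\mathsf{LS}$, $\mathsf{SR}$ or $\mathsf{RR}$, or if it contains no initial symbol.

We can compute $\Gamma$ and $\varphi$ such that:

- $\mathsf H$ occurs in some row iff $\mathcal M$ halts;
- $\varphi$ maps every pair containing $\mathsf H$ to $\mathsf H$;
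- any other pair is mapped to an initial symbol iff it is not coherent.

This is the usual simulation. Row 1 is the initial configuration. One step of $\mathcal M$ takes two rows, the first of which lists the pairs of neighbouring cells. Incoherent pairs never occur in a row, so their images can be chosen freely.

A *rule* is a triple $(c',c'',c)\in\Gamma^3$ such that $c$ is initial or $c=\varphi(c',c'')$.

### Parameters

Give each $c\in\Gamma$ two numbers $\mathrm{left}(c)$ and $\mathrm{right}(c)$. These numbers are pairwise distinct multiples of 4, all at least 8, and $\rho$ is the largest. Let $r$ be twice the number of rules plus 19, and let $k=2r+1$. Choose primes $\ell\ge2\rho+4$, $d\ge100k^2\ell$ and $\nu>d$, and put
$$n=4d\nu,\qquad N=6n+2\ell k,\qquad m=2n+\ell k .$$
Since $\ell k$ is coprime to $2n$, and $3m-N=\ell k$, we have
$$\gcd(N,d\ell)=\gcd(m,2dN)=1.\tag{2}$$

We take $\nu$ large enough, and asymptotic notation refers to $\nu\to\infty$ with the other constants fixed. All our requirements on $\nu$ are decidable, so a suitable value can be computed.

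### The blocks

There will be $r$ blocks, each *slow* or *fast*. We give them distinct indices, in $[0,r)$ for the slow blocks and in $[r,k)$ for the fast ones. The block with index $i$ is a word of length $N$,
$$1^{\ell i}\,0^{\ell(k-i)}\;\;Z\;\;0^{\ell j}\,1^{\ell(k-j)},\qquad j=(i-r)\bmod k .$$
Its *body* $Z$ consists of $n$ *frames* of length 6, taken from this table.

| | plain frame | flagged frame |
|---|---|---|
| slow block | 110000 | 101000 |
| fast block | 111100 | 101110 |

A *signature* of value $a$ replaces $a/2$ consecutive frames of a slow block by $1^a0^{2a}$, or $a/4$ consecutive frames of a fast block by $1^a0^{a/2}$. This preserves the length and the number of 1's. A block *carries* $c\in\Gamma$ if it has signatures of values $\mathrm{left}(c)$ and $\mathrm{right}(c)$, starting at the positions
$$x_L=\ell k+3n/2,\qquad x_R=\ell k+9n/2 .$$

Blocks also have *tests*. A test $(z,a)$ asks for a streak of length exactly $a$ starting at offset $z$ of a window, defined below. It inspects the offsets $z-1,\ldots,z+a$. There are three kinds of blocks.

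- The **pad** is slow, has plain frames, carries $\mathsf L$, and has no test.
- Each rule $(c',c'',c)$ has a slow and a fast **rule block**. Both carry $c$. Their frames are flagged if $c=\mathsf H$, and plain otherwise. The slow one has the tests
$$(x_R-N/2,\ \mathrm{right}(c'))\quad\text{and}\quad(x_L+N/2,\ \mathrm{left}(c'')).$$
The fast one has the same tests, with both offsets increased by $d$.
- There is a **descent block** for each of the 18 offsets $z=7\ell k\alpha+\beta$, where $1\le\alpha\le3$ and $1\le\beta\le6$. It is fast, has no signature, and has the single test $(z,1)$. Its frames are flagged, except for the frame containing position $z$, which is plain. Note that $z+1<d$.

Let $\mathcal B$ be the set of blocks. Call a block *flagged* if it has flagged frames. A slow block has $K=2n+\ell r$ ones and a fast block has $K+m$ ones, and
$$m+2K=N-\ell .\tag{3}$$

In a concatenation of blocks, the streaks outside the bodies have lengths divisible by $\ell$. The streaks in frames have length at most 4. This has two consequences.

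- **(S1)** A streak of length $\mathrm{left}(c)$ starts only at position $x_L$ of a block carrying $c$. The same holds for $\mathrm{right}(c)$ and $x_R$.
- **(S2)** Streaks of length 1 occur only in flagged frames, and every flagged frame begins with one.

**Lemma 5.1.** *The set $\mathcal B$ is separated modulo $m$ at every time in $[\ell k,N-\ell k]$.*

*Proof.* Consider blocks with indices $i>i'$ and corresponding numbers $j,j'$. Let $\Delta$ be the difference of their heights. It is 0 until time $\ell i'$. It then rises by one at each step to $\ell(i-i')$, and stays there until the bodies begin.

After $t$ letters of its body, a slow block has gained $t/3$ ones and a fast block $2t/3$, up to an error of at most $\rho$. So in the bodies
$$2\le\ell-2\rho\le\Delta\le\ell(k-1)+2n+2\rho\le m-2 .$$

If both blocks are slow or both are fast, then $\Delta=\ell(i-i')$ at the end of the bodies, and $j-j'=i-i'$. In the last part, $\Delta$ stays constant, falls by one at each step to 0, and stays there.

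Otherwise $\Delta=\ell(i-i')+2n$ at the end of the bodies, and $j'-j=k-(i-i')$. In the last part, $\Delta$ stays constant, rises by one at each step to $m$, and stays there. ∎

### Solutions

Let $u=B_0\cdots B_{J-1}$ be a concatenation of $J\geq1$ blocks. Define the *lags* by $\lambda_0=0$ and
$$\lambda_{j+1}=\lambda_j+d\ \text{ if $B_j$ is slow},\qquad\lambda_{j+1}=\lambda_j-d\ \text{ if $B_j$ is fast}.$$
The *window* of $B_j$ is the interval $[p_j,p_{j+1})$, where $p_j=jN-\lambda_j$. We call $u$ a *block solution* if $\lambda_J=0$ and, for every test $(z,a)$ of every $B_j$, a streak of $u$ of length $a$ starts at position $p_j+z$.

**Lemma 5.2.** *If there is a block solution, then $\mathcal M$ halts.*

*Proof.* By (S1), a rule block $B_j$ has lag $\lambda_j=wN+N/2$ if it is slow, and $\lambda_j=wN+N/2+d$ if it is fast, for some integer $w$. Its tests say that $B_{j-w-1}$ carries $c'$ and $B_{j-w}$ carries $c''$. We call these two blocks its *parents*. All lags are multiples of $d$, and $d$ does not divide $N/2$. So $\lambda_j\ge0$ implies $w\ge1$, and the parents then come before $B_j$.

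It follows that if $\lambda_j\ge0$ and $B_j$ is a pad or a rule block, then $\lambda_{j+1}\ge d$. Since $\lambda_J=0$, some block is a descent block, hence flagged. Let $B_{j^*}$ be the first flagged block. Then $\lambda_j\ge0$ for all $j\le j^*$.

The block $B_{j^*}$ is not a descent block. With lag 0, its test would look at its own plain frame. With lag at least $d$, its test would look at an earlier block. In both cases the test fails by (S2). So $B_{j^*}$ is a rule block carrying $\mathsf H$, and no earlier block carries $\mathsf H$.

We claim the following for $i\le i'\le j^*$. If $B_i,\ldots,B_{i'}$ carry a word whose pairs of neighbours are all coherent, then this word is a factor of a row. We use induction on $i'$.

If one symbol of the word is initial, then all are, and the word is a factor of row 0.

Otherwise all these blocks are rule blocks, and each carries the image under $\varphi$ of the symbols of its parents. These images are not initial and the parents do not carry $\mathsf H$, so each pair of parents is coherent. Consecutive lags differ by $d$, which is small compared with $N$, so all these blocks have the same $w$. Their parents are therefore the consecutive blocks $B_{i-w-1},\ldots,B_{i'-w}$. By induction the parents carry a factor of a row, and our word is a factor of the next row.

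Taking $i=i'=j^*$ shows that $\mathsf H$ occurs in a row. ∎

**Lemma 5.3.** *If $\mathcal M$ halts, there are arbitrarily long block solutions such that $\lambda_j\ge Nd$ whenever $N\le j\le J-N$.*

*Proof.* Some factor $v$ of row 0 produces $\mathsf H$ after $|v|-1$ applications of $\varphi$. By (2), there are arbitrarily large $w>|v|$ such that $\lambda=wN+N/2$ is a multiple of $d$. Take one with $\lambda\ge Nd$. The solution has three phases.

*Ascent.* Write $\lambda/d$ pads. There are more than $w$ of them, and the lag is now $\lambda$.

*Computation.* Write slow and fast rule blocks alternately, so that their lags are $\lambda$ and $\lambda+d$. The parents of $B_j$ are then $B_{j-w-1}$ and $B_{j-w}$. Let $c_j$ be the symbol carried by $B_j$. The first $|v|$ of these blocks spell $v$, which is allowed since initial symbols may have any parents. After them we take
$$c_j=\varphi(c_{j-w-1},c_{j-w}).$$
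Eventually $\mathsf H$ appears. If $c_j=\mathsf H$, then $c_{j+w}=c_{j+w+1}=\mathsf H$. Since $w$ and $w+1$ are coprime, all late enough symbols are $\mathsf H$. We stop when the last $w+1$ blocks carry $\mathsf H$ and the lag is $\lambda$.

*Descent.* Write $\lambda/d$ descent blocks, choosing them one by one. When we choose $B_j$, the lag is in $[d,\lambda]$. So the interval $[p_j,p_j+d)$ lies within flagged blocks that are already written.

In these blocks, the positions outside flagged frames form gaps of length at most $2\ell k$. A gap is a junction between two bodies, a signature, or the plain frame of a descent block. An interval of length $d$ meets at most two gaps. The 18 offsets form three clusters of six consecutive numbers, and a gap meets at most one cluster.

Hence some cluster, shifted by $p_j$, lies entirely in flagged frames and contains the beginning of one. By (S2), the test of the corresponding descent block holds. After the last descent block the lag is 0. ∎

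## 6. Undecidability for Three Pairs and Three Loops

We translate the block system into a jump system, and then into a simple one. Both steps use Lemma 4.4.

### The first jump system

Put
$$Q=Nm,\qquad a_0=Q-d(N-\ell),\qquad a_1=Q+d(N+\ell),\qquad\delta=a_1-a_0=2dN .$$
For a binary word $w$, let $A(w)=a_0|w|_0+a_1|w|_1$. Then $A(w)=Q|w|+\Phi(w)$, where
$$\Phi(w)=d\,\big(N(|w|_1-|w|_0)+\ell|w|\big).$$
By (3), $A(B)=Q(N-d)$ for a slow block and $A(B)=Q(N+d)$ for a fast block. Hence $A(B_0\cdots B_{j-1})=Qp_j$.

By (2) and Lemma 5.1, Lemma 4.4 applies to $\mathcal B$ with the jumps $a_0,a_1$. Let $R\subseteq[0,Q)$ be the resulting set of residues. With $s=0$, the mark reached after the prefix $B_{<t}$ of a block $B=B_j$ has residue $\Phi(B_{<t})\bmod Q$. It lies in the expansion of the letter of $u$ at position
$$p_j+t+\lfloor\Phi(B_{<t})/Q\rfloor .\tag{4}$$

**Lemma 6.1.** *For each block $B$ and each offset $z$ inspected by a test of $B$, there is $t\in[\ell k,N-\ell k]$ such that*
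$$t+\lfloor\Phi(B_{<t})/Q\rfloor=z\qquad\text{and}\qquad dN\le\Phi(B_{<t})\bmod Q<Q-dN .$$

*Proof.* Let $B$ be a rule block. Then $z=\gamma N+O(1)$ with $\gamma\in\{1/4,3/4\}$. In the body, $2h_B(t)-t=\pm t/3+O(1)$, with sign $+$ for a fast block and $-$ for a slow one. Also $m=N/3+O(1)$. So for all $t$ with $|t-z|\le d$,
$$\Phi(B_{<t})/Q=\pm\gamma d+o(1).$$
As $d$ is odd, the fractional part of $\pm\gamma d$ is $1/4$ or $3/4$. So $t=z-\lfloor\pm\gamma d\rfloor$ has the required properties.

Let $B$ be a descent block. Then $7\ell k\le z<d$, and we take $t=z$. The index of $B$ is at least $r$, so
$$2h_B(t)-t\ \ge\ 2\ell r-\ell k+(t-\ell k)/3-2\rho\ \ge\ 1 .$$
Therefore $dN\le\Phi(B_{<t})\le2d^2N$. This is less than $Q-dN$, since $Q=\Theta(N^2)$. ∎

For each $B$ and $z$ as in the lemma, fix such a $t$ and call $\Phi(B_{<t})\bmod Q$ a *test residue*. It *demands* the bit that the test requires at offset $z$. By Lemmas 5.1 and 4.4(1), it is the residue of no other proper prefix of a block. There are at most $2r(\rho+2)\le k\ell$ test residues.

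Call a position in $[0,Q)$ *blocked* if it lies in $(R+\{a_0,a_1\})\bmod Q$ but not in $R$. Call it *free* if it is neither in $R$ nor blocked. At most $3kN$ positions are not free. We require the following of two words $W_0,W_1\in\{0,1\}^Q$.

- At a test residue demanding $i$, the word $W_i$ has a 1 and $W_{1-i}$ has a 0.
- At the other positions in $R$, both words have a 1.
- At blocked positions, both words have a 0.

**Lemma 6.2.** *Whatever the letters at the free positions, the solutions of $\mathcal J_1=(Q,W_0,W_1,a_0,a_1,0)$ are exactly the block solutions.*

*Proof.* Let $u$ be a solution of $\mathcal J_1$. Its first mark has residue $0\in R$. If a mark has its residue in $R$, then the residue of the next mark is in $R$ or is blocked, and the latter is excluded. So $u\in\mathcal B^*$ by Lemma 4.4(2).

Now let $u$ be any non-empty word in $\mathcal B^*$. The condition $A(u)=Q|u|$ says that $\lambda_J=0$. A mark that is not at a test residue reads a 1. By (4) and Lemma 6.1, the marks at test residues all read 1 iff all the tests hold. ∎

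### The second jump system

We use the free positions to make $\{W_0,W_1\}$ itself a separated set. Let $M=4\delta+1$.

The interval $[0,dN)$ has at most $3kN$ positions that are not free. Since $d\ge100k^2\ell$, it contains an interval $I$ of $k\ell+2$ free positions. Likewise $[Q-dN,Q)$ contains such an interval $I'$. All test residues lie between $I$ and $I'$. There are $\Theta(N^2)$ free positions between $I$ and $I'$, whereas $M$ and $m$ are $O(N)$. We fill the free positions in three steps.

1. Put 1 in $W_0$ and 0 in $W_1$ at the positions of $I\cup I'$. Do the same at as many free positions between $I$ and $I'$ as are needed to obtain $|W_0|_1=|W_1|_1+M$.
2. Put 1 in both words at fewer than $m$ further free positions, so that $Ma_1+\delta|W_1|_1\equiv1\pmod m$. This is possible by (2).
3. Put 0 in both words at the remaining free positions.

The difference $h_{W_0}-h_{W_1}$ is 0 before $I$, and rises by one at each step through $I$. It also rises by one at each step through $I'$, and equals $M$ afterwards. In between, it can decrease only at test residues, of which there are at most $k\ell$. So it stays in $[2,M-2]$ there. Hence $\{W_0,W_1\}$ is separated modulo $M$. Both words begin with 1, since 0 is in $R$ and is not a test residue.

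Now put
$$P=QM,\qquad g_0=Ma_1+\delta|W_1|_1,\qquad g_1=g_0-Q\delta=Ma_0-\delta|W_0|_0 .$$
With these jumps, $G(w)=g_0|w|-Q\delta|w|_1$. This gives
$$G(W_0)=Pa_0,\qquad G(W_1)=Pa_1.\tag{5}$$

We have $g_0\equiv1\pmod m$ and $g_0\equiv a_1\equiv d\ell\pmod N$, so $\gcd(g_0,Q)=1$. Also $\gcd(\delta,M)=1$. Thus Lemma 4.4 applies to $\{W_0,W_1\}$, with length $Q$, modulus $M$ and $e=-\delta$. Let $R'\subseteq[0,P)$ be the resulting set of residues. It contains $g_1 \bmod P$, the residue of the prefix 1.

Since $3Q/4\le a_0<Q$ and $M>4\delta$, we have $P/2\le g_1<P$. So the number $s=P-1-g_1$ satisfies $0\le s<g_1<g_0$. Define $U\in\{0,1\}^{P-1}$ by
$$U[z]=1\iff(z-s)\bmod P\in R' ,$$
and let $\mathcal J_2$ be the simple jump system $(P,U0,U1,g_0,g_1,s)$.

**Lemma 6.3.** *The solutions of $\mathcal J_2$ are exactly the words $W(u)$, where $u$ is a solution of $\mathcal J_1$.*

*Proof.* Let $v$ be a solution of $\mathcal J_2$. Each mark $s+G(v_{<t})$ reads either a 1 of $U$ or the position $P-1=s+g_1$. In both cases $G(v_{<t})\bmod P\in R'$. By Lemma 4.4(2), $v=W(u)$ for some $u$.

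Now let $v=W(u)$ for any non-empty $u$. By (5), $G(v)=P\,A(u)$, and $|v|=Q|u|$. So $G(v)=P|v|$ iff $A(u)=Q|u|$.

By Lemma 4.4(1), the marks with residue $P-1$ are exactly those reached after the first letter of a factor $W_{u[t]}$. All other marks read a 1 of $U$. The mark after the first letter of $W_{u[t]}$ is at position $P\,A(u_{<t})+P-1$, so it reads the letter $v[A(u_{<t})]$. This is precisely the letter of $W(u)$ at mark number $t$ of $u$ in $\mathcal J_1$. ∎

Lemmas 5.2, 5.3, 6.2 and 6.3 show that $\mathcal J_2$ has a solution iff $\mathcal M$ halts. Together with Proposition 4.2, this gives our main result.

**Theorem 6.4 (Three pairs suffice).** *PCP(3) is undecidable, even for non-erasing morphisms into $\{0,1\}^*$. Hence PCP($k$) is decidable iff $k\le2$.*

### Back to FIFO machines

A FIFO machine can only follow a solution while its $y$-side is ahead of its $x$-side. The lower bound on the lags in Lemma 5.3 ensures this, except near the two ends.

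**Theorem 6.5.** *Reachability and control-state reachability are undecidable for FIFO machines with one channel and three loops.*

*Proof.* Let $x,y$ be the instance of PCP(3) built from $\mathcal M$, and let $b=2N^2PQ$. Take a control state $q$ with one loop for each $i\in\{\mathsf a,\mathsf b,\mathsf f\}$. This loop sends $y(i)$ and then retrieves $x(i)$.

Call $v$ an *entry word* if $x(\sigma_1)\,v=y(\sigma_1)$ for some $\sigma_1$ of length $b$. Call $v'$ an *exit word* if $v'\,y(\sigma_3)=x(\sigma_3)$ for some $\sigma_3$ of length $b$. These two finite sets are computable. We claim that $\mathcal M$ halts iff $(q,v')$ is reachable from $(q,v)$ for some entry word $v$ and some exit word $v'$.

If a sequence $\sigma_2$ of loops gives such a run, then $v\,y(\sigma_2)=x(\sigma_2)\,v'$. So $\sigma_1\sigma_2\sigma_3$ is a solution of the instance, and $\mathcal M$ halts.

Conversely, suppose that $\mathcal M$ halts. Take a block solution as in Lemma 5.3, long enough that the corresponding solution $\sigma$ of the instance has length more than $2b$. We have $|\sigma|=PQ\,p_J$. Let $\pi$ be a prefix of $\sigma$ with $b\le|\pi|\le|\sigma|-b$. Windows have length less than $2N$, so
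$$PQ\,p_j\le|\pi|\le PQ\,p_{j+1}\qquad\text{for some } j \text{ with } N\le j<J-N .$$

The first $j$ blocks account for $jNQ$ marks of $\mathcal J_2$, all before position $PQ\,p_j$. So $\pi$ has at least $jNQ$ letters $\mathsf f$, and $y(\pi)$ has at least $jNPQ$ ones. The word $x(\pi)$ has exactly $|\pi|$ ones. Since $\lambda_{j+1}>N$, we have $p_{j+1}<jN$, so $x(\pi)$ has fewer ones than $y(\pi)$.

Both are prefixes of $x(\sigma)$, so $x(\pi)$ is a prefix of $y(\pi)$. Write $\sigma=\sigma_1\sigma_2\sigma_3$ with $|\sigma_1|=|\sigma_3|=b$. The loops $\sigma_2$ can then be fired, and they lead from an entry word to an exit word. This proves the claim.

Finally, add an initial state, with a path to $q$ that sends $v$ for each entry word $v$. Add a final state, with a path from $q$ for each exit word $v'$. As in the reduction of Sutre presented in [FP20], this path sends a new letter $\#$ and retrieves $v'\#$. No loop is created. Starting with an empty channel, the final state is reachable iff $\mathcal M$ halts, and the channel is then empty. ∎

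## 7. Conclusion and Perspectives

Reachability for FIFO machines is decidable with at most two loops and undecidable with three. The same threshold holds for the number of pairs in Post's correspondence problem. For verification by sub-machines, this means that a pair of loops through a common state can be analysed exactly between two given configurations. No procedure can do so for every triple of loops, even if two of them only send a single letter and retrieve a fixed word.

Several questions remain. Theorem 3.1 gives no complexity bound. It also does not cover control-state reachability, where the lengths of the final channel contents are unknown. The pad block can be repeated forever, so our construction says nothing about termination with three loops. Finally, many undecidability results for matrix semigroups and automata start from PCP with a fixed number of pairs, and their bounds can now be revisited.
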